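\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{knowntheorem}{Theorem}
\renewcommand{\theknowntheorem}{\Alph{knowntheorem}}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{open}[theorem]{Open Problem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\operatorname{dom}}

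\title{Pseudorandom sets with no arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k\ge 3$, we construct subsets of $\Z/N\Z$ which have no $k$-term arithmetic progression, yet contain the expected number of copies of every fixed linear configuration that does not include such a progression. Their density is the largest possible, up to a factor $1+o(1)$ in the exponent. In particular, a set with no $3$-term progression can be uniform in all Gowers norms, which gives a negative answer to a question of Gowers and Green about the relative Szemer\'edi theorem. We deduce that no conditions on counts of simplex-free hypergraphs imply a sparse simplex removal lemma. In the other direction, we show that a Gowers norm of high enough order does suffice when it decays like an arbitrarily small power of the density.
\end{abstract}

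\maketitle

\section{Introduction}

The proof by Green and Tao \cite{GT} that the primes contain long arithmetic progressions rests on an extension of Szemer\'edi's theorem \cite{Sz} to dense subsets of sparse pseudorandom sets. We recall this in the form due to Conlon, Fox and Zhao. Throughout, $N$ is a prime tending to infinity, $\Z_N:=\Z/N\Z$, and ``$k$-AP'' stands for ``$k$-term arithmetic progression''.

\begin{knowntheorem}[Relative Szemer\'edi theorem \cite{CFZ15}]\label{thm:cfz}
Let $k\ge3$ and $\delta>0$. Suppose that $\nu:\Z_N\to[0,\infty)$ satisfies $\E_x\prod_{\psi\in\Psi}\nu(\psi(x))=1+o(1)$ for every subset $\Psi$ of the $k2^{k-1}$ linear forms
\begin{equation}\label{eq:cfz-forms}
 \sum_{i\ne j}(j-i)\,x_i^{(\omega_i)}\qquad\qquad \left(1\le j\le k,\ \ \omega\in\{0,1\}^{[k]\setminus\{j\}}\right).
\end{equation}
Then for some $c(k,\delta)>0$, every $f$ with $0\le f\le\nu$ and $\E[f]\ge\delta$ satisfies
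\[
 \E_{x,d}\,f(x)f(x+d)\cdots f(x+(k-1)d)\ge c(k,\delta)-o(1).
\]
\end{knowntheorem}

The hypothesis of Theorem \ref{thm:cfz} is long, and it already includes a count of the $k$-APs in $\nu$. One would prefer to assume only that $\nu-1$ is small in some norm, and much of the work on sparse regularity methods has this aim (see \cite{Con} for a survey). For $3$-APs in a set of density $p$, it is enough that the nontrivial normalized Fourier coefficients of $\nu$ be $o(p^2)$ \cite{KRSS,CFZ14}. For translation-invariant equations in five or more variables no rate is needed: it follows from the Schatten-norm regularity method of Pascadi \cite{Pas}, which builds on \cite{CFSZ}, that $\|\nu-1\|_{U^2}=o(1)$ suffices. For $3$-APs, that method also requires an $\ell^q$ bound with $q<3$ on the Fourier coefficients of $f$. The natural norms to try for progressions are the Gowers norms $U^s$ of higher order, and the following question is recorded in \cite{CFZ15,BB}; see also \cite{Gow10}.

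\begin{question}[Gowers, Green]
Given $k\ge3$, is there an $s$ such that the relative Szemer\'edi theorem holds under the single assumption $\|\nu-1\|_{U^s}=o(1)$? Does this assumption at least force the support of $\nu$ to contain a nontrivial $k$-AP?
\end{question}

Conlon, Fox and Zhao \cite{CFZnote} gave a positive answer for $\nu\le 1/p$ under the stronger assumption $\|\nu-1\|_{U^{k-1}}=o(p^{k-1})$. Bennett and Bohman \cite{BB} showed, using the random greedy process, that $s$ must exceed $1+\log_2(k-1)$ when this is an integer. For graphs, Sah, Sawhney, Tidor and Zhao \cite{SSTZ} refuted conjectures of Bollob\'as and Riordan \cite{BR} with an example in which all triangle-free graphs have the expected counts, while the triangle count is off by a constant factor.

In this paper we answer both parts of the question in the negative, for every $k$. In fact, we show that linear forms conditions can only force a $k$-AP for the trivial reason.

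\begin{notation}[Systems of forms]
A \emph{system} is a finite set $\Psi$ of non-constant affine-linear forms with integer coefficients, in some number $d$ of variables. For $\nu:\Z_N\to\R$ we write
\[
 t(\Psi,\nu):=\E_{x\in\Z_N^d}\prod_{\psi\in\Psi}\nu(\psi(x)).
\]
A subset of $\Z_N$, or a system, is \emph{$k$-AP-free} if no $k$ distinct members of it form an arithmetic progression. For a nonempty $S\subset\Z_N$, we put $\nu_S:=\frac{N}{|S|}\one_S$. Finally, $\alpha_k(N)$ is the largest density of a $k$-AP-free subset of $\Z_N$.
\end{notation}

\begin{theorem}[Pseudorandom progression-free sets]\label{thm:main}
Let $k\ge3$, and let $\mF$ be a finite family of $k$-AP-free systems. There exist $c,C>0$ such that the following holds for all large primes $N$, with $\alpha:=\alpha_k(N)$. There is a $k$-AP-free set $S\subset\Z_N$ with
\[
 \frac{|S|}{N}\ge\alpha\exp\left(-C\sqrt{\log(1/\alpha)}\right)
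 \qquad\text{and}\qquad
 \max_{\Psi\in\mF}\,|t(\Psi,\nu_S)-1|\le\big(\log(1/\alpha)\big)^{-c}.
\]
Consequently, there is a single sequence of $k$-AP-free sets $S_N\subset\Z_N$, of density $\alpha_k(N)^{1+o(1)}$, such that $t(\Psi,\nu_{S_N})\to1$ for every $k$-AP-free system $\Psi$.
\end{theorem}

\begin{remark}
The hypothesis on $\mF$ is necessary. If $\Psi$ contains a $k$-AP, then its common difference vanishes for at most a $1/N$ fraction of the points $x$. So any set $S$ of density $N^{-o(1)}$ with $t(\Psi,\nu_S)\gg1$ contains a nontrivial $k$-AP.
\end{remark}

\begin{remark}
The density is within a factor $\alpha^{o(1)}$ of the maximum, whatever the true size of $\alpha_k(N)$ may be. Thus a bound in Szemer\'edi's theorem for sets obeying these linear forms conditions implies nearly the same bound for all sets.
\end{remark}

We deduce Theorem \ref{thm:main} from a statement about random sets. It says that the distribution of a $k$-AP-free set can be almost $m$-wise independent on every tuple where this is not plainly impossible.

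\begin{theorem}[Almost independent progression-free sets]\label{thm:random}
Fix $k\ge3$ and $m\ge2$. Let $N$ be a large prime, $\alpha:=\alpha_k(N)$ and $\ell:=\log(1/\alpha)$. There exist $p\ge\alpha e^{-O_{k,m}(\sqrt\ell)}$ and a random set $S\subset\Z_N$, which is always $k$-AP-free, such that
\[
 \P(X\subset S)=\left(1+O_{k,m}\big(\ell^{-1/(9m^2)}\big)\right)p^{|X|}
\]
for every $k$-AP-free set $X\subset\Z_N$ with $|X|\le m$.
\end{theorem}

The proof uses partial colorings of $\Z_N$ which are \emph{rigid}, meaning that every fully colored $k$-AP is monochromatic. It has three parts.
\begin{itemize}
\item[1.] A \emph{substitution lemma} (Lemma \ref{lem:sub}). We intersect each color class with its own independent copy of a random $k$-AP-free set. The result is still $k$-AP-free, and the correlations of the inner set only affect points that share a color.
\item[2.] A \emph{spreading lemma} (Proposition \ref{prop:spread}). Behrend's construction gives rigid colorings with $L$ colors and density $e^{-O(\sqrt{\log L})}$. Substituting into them replaces correlations of size $e^g$ by correlations of size $e^{O(\sqrt g)}$. After repeating this, the correlations are bounded and little density has been lost.
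\item[3.] A \emph{coloring lemma} (Proposition \ref{prop:color}). We build a much sparser rigid coloring whose domain is almost independent on $k$-AP-free tuples. One last substitution removes the bounded correlations.
\end{itemize}
In the third part, many coordinates each have a negligible effect on the configurations that we count; this idea comes from the tensor-power example in \cite{SSTZ}. Placing independently randomized copies of one example on different cells is also a known device, used for instance in \cite{FP}.

\subsection{Results about Gowers norms}
The vertices of a cube contain no $3$-AP, so the case $k=3$ of Theorem \ref{thm:main} settles the question above.

\begin{corollary}[Gowers-uniform sets with no $3$-AP]\label{cor:gowers}
For every $s\ge2$ there exist $c,C>0$ such that for all large primes $N$, there is a $3$-AP-free set $S\subset\Z_N$ of density $p$, with
\[
 e^{-C\sqrt{\log N}}\le p=o(1)\qquad\text{and}\qquad \|\nu_S-1\|_{U^s}\le\big(\log(1/p)\big)^{-c}.
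\]
Hence for no $k\ge3$ and no $s$ can the hypothesis of Theorem \ref{thm:cfz} be replaced by $\|\nu-1\|_{U^s}=o(1)$.
\end{corollary}

\begin{remark}
The choice of group matters. In any abelian group of order $N$, the trivial cubes show that a set of density $p$ has $\|\nu_S\|_{U^s}^{2^s}\ge N^{-s}p^{1-2^s}$. So a bounded $U^7$ norm forces $p\gg N^{-7/127}$, and in $\Z_3^n$ such a set contains a $3$-AP by the theorem of Ellenberg and Gijswijt \cite{EG}.
\end{remark}

The logarithmic decay in Corollary \ref{cor:gowers} cannot be improved to a power of $p$ whose exponent is independent of $s$. This follows from the next result, which lowers the exponent in \cite{CFZnote} at the cost of a higher-order norm. It is proved in Appendix \ref{app}.

\begin{theorem}[Any power of the density suffices]\label{thm:positive}
For every $k\ge3$ and $\eps>0$ there is an $s$ with the following property. If $p=p(N)\in(0,1]$ and $\nu:\Z_N\to[0,1/p]$ satisfies $\|\nu-1\|_{U^s}=o(p^\eps)$, then $\nu$ satisfies the hypothesis of Theorem \ref{thm:cfz}.
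\end{theorem}

We do not determine the threshold between these two rates.

\begin{open}
Are there $s$ and $C$ such that, for large $N$, every $S\subset\Z_N$ of density $p=o(1)$ with $\|\nu_S-1\|_{U^s}\le(\log(1/p))^{-C}$ contains a nontrivial $3$-AP?
\end{open}

\subsection{Results about hypergraphs}
Pascadi \cite[\S2.3]{Pas} asked for a hypergraph version of his regularity method, and suggested the generalized Gowers norms of Hatami \cite{Hat} and of Conlon and Lee \cite{CL} as substitutes for the Schatten norms. Sparse removal lemmas do hold for some hypergraphs, such as the one treated in \cite{BRRS}. We show that for the simplex, the case needed for Szemer\'edi's theorem, no condition on counts of simplex-free hypergraphs is enough.

Let $k=r+1$. We consider $r$-uniform hypergraphs whose vertices are split into $k$ labeled classes, with each edge meeting $r$ different classes; homomorphisms must preserve the classes. A \emph{simplex} is a set of $k$ vertices spanning $k$ edges.

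\begin{corollary}[Pseudorandom Ruzsa--Szemer\'edi hypergraphs]\label{cor:hyper}
For every $r\ge2$ there are such hypergraphs $G_N$, with classes of size $N$, and densities $p=N^{-o(1)}$, for which the following hold.
\begin{itemize}
\item[$(i)$.] For each class, exactly $pN^r$ edges miss that class.
\item[$(ii)$.] Every edge lies in exactly one simplex.
\item[$(iii)$.] Every fixed simplex-free $F$ has $(1+o(1))\,p^{e(F)}N^{v(F)}$ homomorphisms to $G_N$.
\end{itemize}
\end{corollary}

\begin{remark}
Thus $G_N$ has only $pN^r=o(p^kN^k)$ simplices, but one must delete a $1/k$ fraction of its edges to destroy them. By $(iii)$, its normalized edge indicators are within $o(1)$ of the constant $1$ in every norm defined by counting a fixed $r$-partite $r$-uniform hypergraph. For $r=2$ these include the Schatten norms $S^4,S^6,\dots$, and the constant-factor deficit of triangles in \cite{SSTZ} is replaced, in the tripartite setting, by an almost total one.
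\end{remark}

\section{Notation and preliminaries}

\subsection{Asymptotic notation and known results}
We write $[n]:=\{1,\dots,n\}$, and $f\ll g$ for $f=O(g)$. From now on $k\ge3$ and $m\ge2$ are fixed, implied constants may depend on them, and the prime $N$ is large in terms of them. We keep the notation $\alpha=\alpha_k(N)$ and $\ell=\log(1/\alpha)$.

Behrend \cite{Beh} proved that for every integer $L\ge2$, there is a set $T\subset\{0,\dots,L-1\}$ with $|T|\ge Le^{-O(\sqrt{\log L})}$ in which $t+t''=2t'$ implies $t=t'=t''$. Together with Szemer\'edi's theorem, the case $L=\lfloor N/2\rfloor$ gives
\begin{equation}\label{eq:ell}
 \ell\to\infty\qquad\text{and}\qquad\ell\ll\sqrt{\log N}.
\end{equation}

For $s\ge2$ and $f:\Z_N\to\R$, the Gowers norm is defined by
\[
 \|f\|_{U^s}^{2^s}:=\E_{x\in\Z_N,\,h\in\Z_N^s}\prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h).
\]
The Gowers--Cauchy--Schwarz inequality \cite{Gow01} states that
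\begin{equation}\label{eq:gcs}
 \Big|\E_{x,h}\prod_{\omega\in\{0,1\}^s}f_\omega(x+\omega\cdot h)\Big|\le\prod_{\omega\in\{0,1\}^s}\|f_\omega\|_{U^s}.
\end{equation}

\subsection{Random sets and rigid colorings}

\begin{definition}[Spread random sets]
A random set $R\subset\Z_N$ has \emph{density} $\rho>0$ if $\P(x\in R)=\rho$ for every $x$. It is then \emph{$\Gamma$-spread}, where $\Gamma\ge1$, if
\[
 \P(X\subset R)\le(\Gamma\rho)^{|X|}\qquad\text{for all }X\subset\Z_N\text{ with }|X|\le m.
\]
We call $R$ \emph{$k$-AP-free} if all of its outcomes are.
\end{definition}

\begin{definition}[Rigid colorings]
A \emph{coloring} is a random partial function $\chi$ from $\Z_N$ to a fixed finite set. Its density is that of the random set $\dom\chi$. It is \emph{rigid} if, in every outcome, $\chi$ is constant on each $k$-AP contained in $\dom\chi$. For $X\subset\Z_N$, we write
\begin{align*}
 P_1(X)&:=\P(X\subset\dom\chi,\text{ and $\chi$ is injective on }X),\\
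 P_2(X)&:=\P(X\subset\dom\chi,\text{ and $\chi$ is not injective on }X).
\end{align*}
\end{definition}

\begin{lemma}[Substitution]\label{lem:sub}
Let $\chi$ be a rigid coloring of density $\gamma$, and let $R$ be a $k$-AP-free, $\Gamma$-spread random set of density $\rho$. Then there is a $k$-AP-free random set $S$ of density $\gamma\rho$ such that, whenever $|X|\le m$,
\begin{equation}\label{eq:sub}
 P_1(X)\le\frac{\P(X\subset S)}{\rho^{|X|}}\le P_1(X)+\Gamma^mP_2(X).
\end{equation}
\end{lemma}

\begin{proof}
Take a copy $R_\lambda$ of $R$ for each color $\lambda$, with all copies independent of each other and of $\chi$. Let
\[
 S:=\{x\in\dom\chi:\ x\in R_{\chi(x)}\}.
\]
A $k$-AP in $S$ has a single color $\lambda$, so it lies in $R_\lambda$ and is trivial.

Now condition on an outcome of $\chi$ with $X\subset\dom\chi$. The probability that $X\subset S$ is then $\prod_\lambda\P(X\cap\chi^{-1}(\lambda)\subset R)$. This equals $\rho^{|X|}$ if $\chi$ is injective on $X$, and it is at most $(\Gamma\rho)^{|X|}$ in any case. Averaging over $\chi$ gives \eqref{eq:sub}, and the case $|X|=1$ gives the density of $S$.
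\end{proof}

\section{The spreading lemma}

We first turn Behrend's sets into rigid colorings in which two points rarely share a color.

\begin{lemma}[Behrend colorings]\label{lem:behrend}
For every integer $L$ with $2\le L\le N/8$, there is a rigid coloring of density at least $e^{-O(\sqrt{\log L})}$ such that $P_2(X)\le m^2/L$ whenever $|X|\le m$.
\end{lemma}

\begin{proof}
Let $T\subset\{0,\dots,L-1\}$ be Behrend's set, and let $w:=\lfloor N/(8L)\rfloor\ge N/(16L)$. For $t\in T$, put
\[
 I_t:=\{4wt,\ 4wt+1,\ \dots,\ 4wt+w-1\}.
\]
These intervals are disjoint and lie in $[0,N/2)$; we view them inside $\Z_N$. Choose $\theta,\phi\in\Z_N$ uniformly and independently, and set $\chi(x):=t$ if $\theta x+\phi\in I_t$.

Suppose that $a\in I_t$, $a'\in I_{t'}$ and $a''\in I_{t''}$ satisfy $a+a''\equiv2a'\pmod N$. Both sides lie in $[0,N)$, so they are equal as integers. Hence $4w|t+t''-2t'|\le2(w-1)$, which forces $t+t''=2t'$ and so $t=t'=t''$. Applying this to consecutive triples in a $k$-AP shows that $\chi$ is rigid.

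The density of $\chi$ is $|T|w/N\ge|T|/(16L)$. For $x\ne x'$, the values $\theta x+\phi$ and $\theta x'+\phi$ are independent and uniform. So $x$ and $x'$ receive the same color with probability $|T|(w/N)^2\le1/L$, and we finish with a union bound over the pairs in $X$.
\end{proof}

\begin{proposition}[Spreading lemma]\label{prop:spread}
There is a $k$-AP-free, $O(1)$-spread random set of density at least $\alpha e^{-O(\sqrt\ell)}$.
\end{proposition}

\begin{proof}
We claim that the following holds for some constant $C_0=C_0(m)\ge1$.
\begin{quote}
If $1\le g\le\ell$, and $R$ is a $k$-AP-free, $e^g$-spread random set of density $\rho$, then there is a $k$-AP-free, $e^{C_0\sqrt g}$-spread random set of density at least $\rho e^{-C_0\sqrt g}$.
\end{quote}
To see this, let $L:=\lceil e^{gm}\rceil$, so that $2\le L\le N/8$ by \eqref{eq:ell}. Lemma \ref{lem:behrend} gives a rigid coloring of density $\gamma\ge e^{-O(\sqrt g)}$, and Lemma \ref{lem:sub} then gives a $k$-AP-free random set $S$ of density $\gamma\rho$. For $1\le|X|\le m$, the trivial bound $P_1(X)\le1$ yields
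\[
 \P(X\subset S)\le\rho^{|X|}\Big(1+e^{gm}\frac{m^2}{L}\Big)\le(1+m^2)\rho^{|X|}\le\Big(\frac{1+m^2}{\gamma}\cdot\gamma\rho\Big)^{|X|}.
\]
As $g\ge1$, we have $(1+m^2)/\gamma\le e^{C_0\sqrt g}$ for a suitable $C_0$. This proves the claim.

Now start from a uniformly random translate of a largest $k$-AP-free subset of $\Z_N$. It has density $\alpha$, and it is trivially $e^\ell$-spread. Put $g_0:=\ell$. As long as $g_i>4C_0^2$, apply the claim with $g=g_i$ and set $g_{i+1}:=C_0\sqrt{g_i}$. Each step gives $1\le g_{i+1}\le g_i/2$, so the process stops, at a set which is $e^{4C_0^2}$-spread. Its density is at least
\[
 \alpha e^{-(g_1+g_2+\cdots)}\ge\alpha e^{-2g_1}=\alpha e^{-2C_0\sqrt\ell}.\qedhere
\]
\end{proof}

\section{The coloring lemma}

The domain of a Behrend coloring is far from pseudorandom, so we need a different coloring for the last substitution. Its building block is a pair of sets: a small set $\Sigma$, and a set $B$ which looks random except along progressions that start in $\Sigma$.

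\begin{lemma}[One coordinate]\label{lem:one}
Let $Q\le N$ be a sufficiently large integer and let $\beta>0$ be sufficiently small, both in terms of $k$ and $m$. There exist a number $b=\beta(1+O(\beta+1/Q))$ and a random pair $(\Sigma,B)$ of disjoint subsets of $\Z_N$ with the following properties.
\begin{itemize}
\item[$(i)$.] In every outcome, a $k$-AP in $\Sigma\cup B$ whose first term is in $\Sigma$ lies entirely in $\Sigma$.
\item[$(ii)$.] For $x\ne x'$, one has $\P(x\in\Sigma)=1/Q$, $\P(x\in B)=b$ and $\P(x,x'\in\Sigma)\le2/Q^2$.
\item[$(iii)$.] If $|X|\le m$, then $\P(X\subset B)=b^{|X|}+O(1/Q)$.
\item[$(iv)$.] If $X$ is $k$-AP-free, $|X|\le m$ and $y\in X$, then
\[
 \P\big(X\setminus\{y\}\subset B\ \big|\ y\in\Sigma\big)=b^{|X|-1}(1+O(\beta))+O(1/Q).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $z\in\R/Q\Z$, let $\|z\|$ denote the distance from $z$ to $0$. Choose $\theta\in\Z_N$ and $\phi\in\R/Q\Z$ uniformly and independently, and define
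\[
 u(x):=\frac{Q\theta x}{N}+\phi\in\R/Q\Z,\qquad\qquad c(x):=\lfloor u(x)\rfloor\in\Z/Q\Z.
\]
The map $u$ sends progressions to progressions. For each $y$, the value $u(y)$ is uniform and independent of $\theta$. If $h\ne0$ in $\Z_N$, then $Q\theta h/N$ is uniform on $N\ge Q$ equally spaced points, so for every arc $J$,
\begin{equation}\label{eq:arc}
 \P\Big(\frac{Q\theta h}{N}\in J\Big)\le\frac{\operatorname{length}(J)+1}{Q}.
\end{equation}

We call the elements of $\Z/Q\Z$ \emph{cells}. A cell $c$ has \emph{windows}
\[
 W_j(c):=\{c'\in\Z/Q\Z:\ \|c'-jc\|\le2k\}\qquad\qquad(1\le j\le k-1),
\]
each consisting of $4k+1$ cells. We say that $c$ is \emph{regular} if $\|jc\|>4k$ for all $1\le j\le k-1$. The windows of a regular cell are pairwise disjoint. There are $O(1)$ irregular cells, and $0$ is one of them.

Next, \emph{mark} each cell with probability $\beta$, independently of the other cells and of $\theta,\phi$. Call a cell $c$ \emph{blocked} if each of $W_2(c),\dots,W_{k-1}(c)$ contains a marked cell. We define
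\[
 \Sigma:=\{x:\ c(x)=0\},\qquad B:=\{x:\ c(x)\text{ is regular, marked, and not blocked}\}.
\]
These sets are disjoint. A given regular cell is marked and not blocked with probability
\[
 b_0:=\beta\Big(1-\big(1-(1-\beta)^{4k+1}\big)^{k-2}\Big)=\beta(1+O(\beta)),
\]
and this event depends only on the marks in its windows. Let $b$ be $b_0$ times the proportion of regular cells, so that $b=b_0(1+O(1/Q))$.

For $(i)$, let $x_0,\dots,x_{k-1}$ be a progression in $\Sigma\cup B$ with $x_0\in\Sigma$, and write $u_i:=u(x_i)$ and $c_i:=c(x_i)$. Suppose first that $x_j\in\Sigma$ for some $j\ge1$. Since $\|u_0\|,\|u_j\|\le1$ and $ju_i=(j-i)u_0+iu_j$, we have
\[
 \|jc_i\|\le j+|j-i|+i\le3k\qquad\text{for every }i.
\]
So no $c_i$ is regular, and all the terms lie in $\Sigma$. The other possibility is that $x_1,\dots,x_{k-1}\in B$. Then $u_j=ju_1-(j-1)u_0$ gives
\[
 \|c_j-jc_1\|\le1+j+(j-1)\le2k,
\]
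so $W_j(c_1)$ contains the marked cell $c_j$ for each $2\le j\le k-1$. Hence $c_1$ is blocked, which contradicts $x_1\in B$.

The first two claims in $(ii)$ hold because $c(x)$ is uniform. The third follows by conditioning on $u(x)$ and applying \eqref{eq:arc} with $h=x'-x$.

For $(iii)$, let $x\ne x'$ and $1\le i,j\le k-1$. If $W_i(c(x))$ meets $W_j(c(x'))$, then $\|iu(x)-ju(x')\|\le6k$. This event has probability $O(1/Q)$. Indeed, when $i=j$ we apply \eqref{eq:arc} with $h=i(x-x')$, and when $i\ne j$ we fix $\theta$ and use that $(i-j)\phi$ is uniform. So with probability $1-O(1/Q)$ over $\theta$ and $\phi$, the cells $c(x)$ for $x\in X$ are regular and all their windows are disjoint. For such $\theta$ and $\phi$, the events $x\in B$ are independent and have probability $b_0$ each. This gives $(iii)$.

For $(iv)$, put $X':=X\setminus\{y\}$. Since $X$ is $k$-AP-free, for every $x\in X'$ we can fix an index $2\le j(x)\le k-1$ such that
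\[
 x^*:=y+j(x)(x-y)\notin X.
\]
Condition on any value of $u(y)$ in $[0,1)$; this leaves $\theta$ uniform. We claim that with probability $1-O(1/Q)$ over $\theta$:
\begin{itemize}
\item[(a).] the cells $c(x)$, for $x\in X'$, are distinct and regular;
\item[(b).] for all $x,x'\in X'$, one has $c(x')\notin W_{j(x)}(c(x))$.
\end{itemize}
Indeed, if (a) or (b) fails, then one of the quantities
\begin{align*}
 u(x)-u(x')&=\frac{Q\theta(x-x')}{N}&&(x\ne x'),\\
 ju(x)&=ju(y)+\frac{Q\theta j(x-y)}{N}&&(1\le j\le k-1),\\
 u(x')-j(x)u(x)&=(1-j(x))u(y)+\frac{Q\theta(x'-x^*)}{N},
\end{align*}
with $x,x'\in X'$, is within $O(1)$ of $0$. The elements $x-x'$, $j(x-y)$ and $x'-x^*$ are all nonzero, so the claim follows from \eqref{eq:arc}.

Fix a value of $\theta$ satisfying (a) and (b). By (a), the cells $c(x)$ for $x\in X'$ are all marked with probability $\beta^{|X'|}$. By (b), conditioning on this does not affect the marks in any window $W_{j(x)}(c(x))$. Hence each $c(x)$ is blocked with conditional probability at most $(4k+1)\beta$. It follows that
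\[
 \P(X'\subset B\mid y\in\Sigma)=\beta^{|X'|}(1+O(\beta))+O(1/Q),
\]
and we obtain $(iv)$ from our estimate for $b$.
\end{proof}

We now take $M$ independent coordinates, and color a point by the unique coordinate in which it falls into $\Sigma$. The parameter $Q$ must be slightly larger than $M$. If it were smaller, the errors in $(iii)$ would accumulate over the coordinates; if it were much larger, tuples with a repeated color could dominate.

\begin{proposition}[Coloring lemma]\label{prop:color}
Let $M\le\sqrt N$ be an integer which is sufficiently large in terms of $k$ and $m$. There is a rigid coloring of density $\gamma\ge e^{-O(M\log M)}$ such that, for every $k$-AP-free set $X$ with $|X|\le m$,
\[
 P_1(X)=\Big(1+O\big(M^{-1/(4m^2)}\big)\Big)\gamma^{|X|}\qquad\text{and}\qquad P_2(X)\ll M^{-1/4}\gamma^{|X|}.
\]
\end{proposition}

\begin{proof}
Put
\[
 Q:=\lceil M^{1+1/(2m)}\rceil,\qquad\qquad\beta:=M^{-1/(4m^2)},
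\]
and let $(\Sigma_\lambda,B_\lambda)$, for $\lambda\in[M]$, be independent copies of the pair from Lemma \ref{lem:one}. Set
\[
 \chi(x):=\lambda\qquad\text{if $x\in\Sigma_\lambda$, and $x\in B_\mu$ for all $\mu\ne\lambda$}.
\]
A point receives at most one color, since $\Sigma_\mu\cap B_\mu=\varnothing$. The density of $\chi$ is
\[
 \gamma=\frac MQ\,b^{M-1}\ge e^{-O(M\log M)}.
\]
If a $k$-AP lies in $\dom\chi$ and its first term has color $\lambda$, then it lies in $\Sigma_\lambda\cup B_\lambda$. By Lemma \ref{lem:one}$(i)$ it lies in $\Sigma_\lambda$, so all its terms have color $\lambda$. Thus $\chi$ is rigid.

Let $X$ be $k$-AP-free with $1\le r:=|X|\le m$. Our choice of parameters gives
\[
 b^{-m}/Q\ll M^{-1-1/(4m)}\le\beta/M.
\]
So for $y\in X$, parts $(ii)$--$(iv)$ of Lemma \ref{lem:one} yield
\begin{gather}
 \P(X\subset B)=b^r\big(1+O(\beta/M)\big),\label{eq:plain}\\
 \P(y\in\Sigma,\ X\setminus\{y\}\subset B)=Q^{-1}b^{r-1}\big(1+O(\beta)\big).\label{eq:special}
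\end{gather}

There are $M^r(1+O(1/M))$ injective assignments of colors to $X$. Each of them prescribes an event of the form \eqref{eq:special} in $r$ coordinates, and the event \eqref{eq:plain} in the other $M-r$. By independence,
\[
 P_1(X)=M^r\big(Q^{-1}b^{r-1}\big)^rb^{r(M-r)}\big(1+O(\beta)\big)=\gamma^r\big(1+O(\beta)\big).
\]

To bound $P_2(X)$, fix one of the $O(1)$ partitions of $X$ into nonempty blocks $X_1,\dots,X_n$ with $n<r$. There are at most $M^n$ ways to give the blocks distinct colors. In the coordinate given by the color of $X_i$, we keep only the requirement that $X_i\subset\Sigma$, which has probability $O(Q^{-\min(|X_i|,2)})$ by Lemma \ref{lem:one}$(ii)$. In the other $M-n$ coordinates we use \eqref{eq:plain}. So the contribution of this partition to $P_2(X)/\gamma^r$ is
\[
 \ll\frac{b^{r(M-n)}}{b^{r(M-1)}}\prod_{i=1}^n\left(M\,Q^{-\min(|X_i|,2)}\Big(\frac QM\Big)^{|X_i|}\right).
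\]
The first factor is at most $b^{-m^2}\ll M^{1/4}$. A singleton block contributes $1$ to the product, while a larger block contributes
\[
 \frac1M\Big(\frac QM\Big)^{|X_i|-2}\le\frac1M\Big(\frac QM\Big)^{m}\ll M^{-1/2}.
\]
At least one block is not a singleton, so $P_2(X)\ll M^{-1/4}\gamma^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Let $R$ be the $O(1)$-spread set from Proposition \ref{prop:spread}, of density $\rho\ge\alpha e^{-O(\sqrt\ell)}$. Let $\chi$ be the coloring from Proposition \ref{prop:color} with $M:=\lfloor\sqrt\ell/\log\ell\rfloor$, which is an admissible value by \eqref{eq:ell}. Its density is $\gamma\ge e^{-O(\sqrt\ell)}$. Lemma \ref{lem:sub} gives a $k$-AP-free random set $S$ of density $p:=\gamma\rho\ge\alpha e^{-O(\sqrt\ell)}$, and by \eqref{eq:sub},
\[
 \P(X\subset S)=\Big(1+O\big(M^{-1/(4m^2)}\big)\Big)p^{|X|}
\]
for all $k$-AP-free $X$ with $|X|\le m$. It remains to note that $M\ge\ell^{4/9}$ for large $N$.
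\end{proof}

\section{Applications}

\subsection{Linear forms conditions}
We pass from the random set to a single set using the second moment method.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\mF$ contains the system $\{x_1\}$ with a single form. Apply Theorem \ref{thm:random} with $m:=2\max_{\Psi\in\mF}|\Psi|$, and put $\nu:=\one_S/p$ and $\eta:=\ell^{-1/(9m^2)}$. Implied constants may now depend on $\mF$.

We first show that every fixed $k$-AP-free system $\Phi$ with $|\Phi|\le m$ satisfies
\begin{equation}\label{eq:first-moment}
 \E_S[t(\Phi,\nu)]=1+O(\eta).
\end{equation}
Call a point $x$ \emph{good} if the values $\psi(x)$, for $\psi\in\Phi$, are distinct and form a $k$-AP-free set. Since $\Phi$ is $k$-AP-free, a point which is not good is a zero of some nonzero form $\psi-\psi'$ or $\psi-2\psi'+\psi''$, with $\psi,\psi',\psi''\in\Phi$. Such points have proportion $O(1/N)$. By \eqref{eq:ell}, they contribute $O(p^{-m}/N)=O(\eta)$ to $t(\Phi,\nu)$. At each good point, Theorem \ref{thm:random} gives $\E_S\prod_{\psi\in\Phi}\nu(\psi(x))=1+O(\eta)$. This proves \eqref{eq:first-moment}.

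For $\Psi\in\mF$, let $\Psi'$ be the union of two copies of $\Psi$ in disjoint sets of variables, so that $t(\Psi',\nu)=t(\Psi,\nu)^2$. Three forms of $\Psi'$ in progression must belong to the same copy. Otherwise one copy would contain exactly one of them, and the variables of that non-constant form could not cancel. Hence $\Psi'$ is also $k$-AP-free, and applying \eqref{eq:first-moment} to $\Psi$ and $\Psi'$ gives
\[
 \E_S\big[(t(\Psi,\nu)-1)^2\big]\ll\eta.
\]
By Markov's inequality and a union bound, some outcome $S$ satisfies $|t(\Psi,\nu)-1|\le\eta^{1/3}$ for all $\Psi\in\mF$. The system $\{x_1\}$ shows that $|S|=(1+O(\eta^{1/3}))pN$, and therefore $t(\Psi,\nu_S)=1+O(\eta^{1/3})$ for all $\Psi\in\mF$. This proves the first claim, with $c=1/(28m^2)$.

For the second claim, enumerate all $k$-AP-free systems as $\Psi_1,\Psi_2,\dots$. By the first claim, there are thresholds $N_1<N_2<\cdots$ such that for every prime $N\ge N_j$, some $k$-AP-free set $S$ of density at least $\alpha^{1+1/j}$ has $|t(\Psi_i,\nu_S)-1|\le1/j$ for all $i\le j$. We let $S_N$ be such a set when $N_j\le N<N_{j+1}$.
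\end{proof}

\subsection{Gowers norms}

\begin{proof}[Proof of Corollary \ref{cor:gowers}]
For $J\subset\{0,1\}^s$, let $\Psi_J:=\{x+\omega\cdot h:\ \omega\in J\}$. These systems are $3$-AP-free, because $\omega+\omega''=2\omega'$ forces $\omega=\omega'=\omega''$ in $\{0,1\}^s$. Apply Theorem \ref{thm:main} to them with $k=3$. The density $p$ of the resulting set $S$ satisfies $\log(1/p)=(1+o(1))\ell$, so the bounds on $p$ follow from \eqref{eq:ell}. Moreover,
\[
 \|\nu_S-1\|_{U^s}^{2^s}=\sum_{J\subset\{0,1\}^s}(-1)^{|J|}\,t(\Psi_J,\nu_S)=\sum_{J\subset\{0,1\}^s}(-1)^{|J|}\big(t(\Psi_J,\nu_S)-1\big)\ll_s\ell^{-c},
\]
which gives the stated bound after decreasing $c$. Finally, $S$ has no nontrivial $k$-AP for any $k\ge3$. So for $f=\nu=\nu_S$, the average in the conclusion of Theorem \ref{thm:cfz} equals $p^{1-k}/N=o(1)$, although $\E[f]=1$.
\end{proof}

\subsection{Hypergraphs}
We use the standard encoding of progressions as simplices, which goes back to \cite{RS,FR}.

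\begin{proof}[Proof of Corollary \ref{cor:hyper}]
Let $k=r+1$, let $S=S_N$ be the sequence from Theorem \ref{thm:main}, and put $p:=|S|/N$. Let $V_1,\dots,V_k$ be copies of $\Z_N$. A tuple $(x_i)_{i\ne j}\in\prod_{i\ne j}V_i$ is an edge of $G_N$ if
\[
 \psi_j:=\sum_{i\ne j}(j-i)x_i\in S.
\]
Each $\psi_j$ is equidistributed on $\Z_N$, which gives $(i)$.

For $(x_1,\dots,x_k)\in V_1\times\cdots\times V_k$, the values $\psi_1,\dots,\psi_k$ form a progression with difference $x_1+\dots+x_k$. As $S$ is $k$-AP-free, the tuple is a simplex if and only if this difference is $0$ and the common value of the $\psi_j$ lies in $S$. An edge missing $V_j$ extends to such a tuple for exactly one $x_j$, which gives $(ii)$.

For $(iii)$, write $i(v)$ for the class of a vertex $v$ of $F$, and $j(e)$ for the class missed by an edge $e$. The number of homomorphisms from $F$ to $G_N$ is $p^{e(F)}N^{v(F)}t(\Psi_F,\nu_S)$, where $\Psi_F$ consists of the distinct forms
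\[
 \psi_e:=\sum_{v\in e}\big(j(e)-i(v)\big)x_v\qquad\qquad(e\in E(F)).
\]
So it suffices to show that $\Psi_F$ is $k$-AP-free. Suppose that the forms of $k$ distinct edges are in progression. The coefficients of each variable $x_v$ then form a progression of $k$ integers, which is either identically zero or has at most one zero term. Since $x_v$ appears in $\psi_e$ exactly when $v\in e$, every vertex covered by these edges lies in at least $k-1$ of them. Two vertices in the same class never share an edge, and $2(k-1)>k$, so the edges cover at most one vertex from each class. They therefore form a simplex in $F$, a contradiction.
\end{proof}

\appendix

\section{Gowers norms with polynomial decay}\label{app}

Here we prove Theorem \ref{thm:positive}. We follow the usual proof of the generalized von Neumann theorem, with H\"older's inequality at a large exponent in place of Cauchy--Schwarz. High moments are used in a similar way by Kelley and Meka \cite{KM} and in \cite{FHHK}.

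We will need the following consequence of \eqref{eq:gcs}. If $j\ge0$, $n\ge1$ and $s\ge\max(2,nj)$, then
\begin{equation}\label{eq:grid}
 \Big|\E\prod_{\omega\in[n]^j}f\Big(z+\sum_{i=1}^jy_i^{(\omega_i)}\Big)\Big|\le\|f\|_{U^s}^{n^j},
\end{equation}
where $z$ and the $y_i^{(a)}$ are independent and uniform in $\Z_N$. Indeed, the arguments of $f$ are distinct vertices of a cube with base point $z$ whose sides include the $y_i^{(a)}$, and we place the function $1$ at all other vertices.

\begin{lemma}[Counting with a small power loss]\label{lem:holder}
Let $r\ge1$, let $n\ge2$ be even, and let $s\ge nr$ and $N>r$. Let $\psi_1,\dots,\psi_r$ be nonzero, pairwise non-proportional linear forms on $\Z_N^d$. If $0<p\le1$ and $\nu:\Z_N\to[0,1/p]$ has $\|\nu\|_{U^s}\le2$, then every $g:\Z_N\to\R$ satisfies
\[
 \Big|\E_x\,g(\psi_1(x))\prod_{i=2}^r\nu(\psi_i(x))\Big|\le\big(2p^{-1/n}\big)^{r-1}\|g\|_{U^s}.
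\]
\end{lemma}

\begin{proof}
A vector space over $\Z_N$ is not a union of fewer than $N$ proper subspaces. So for each $2\le i\le r$ we can choose $v_i\in\ker\psi_i$ at which no other form vanishes. For $1\le j\le r$, let $\Omega_j:=[n]^{\{2,\dots,j\}}$, which has $n_j:=n^{j-1}$ elements. For $\omega\in\Omega_j$, put
\[
 x_\omega:=x+\sum_{2\le i\le j}h_i^{(\omega_i)}v_i+\sum_{i>j}h_iv_i,
 \qquad\text{and let}\qquad
 I_j:=\E\prod_{\omega\in\Omega_j}\Big(g(\psi_1(x_\omega))\prod_{i>j}\nu(\psi_i(x_\omega))\Big),
\]
where $x$ and all the $h$-variables are independent and uniform. We wish to bound $|I_1|$.

For $j<r$, the factor $W:=\prod_{\omega\in\Omega_j}\nu(\psi_{j+1}(x_\omega))$ does not depend on $h_{j+1}$. Averaging the other factors over $h_{j+1}$ and applying H\"older's inequality, we get
\[
 |I_j|\le\|W\|_{L^{n/(n-1)}}\,I_{j+1}^{1/n}\le\|W\|_{L^\infty}^{1/n}\,(\E W)^{1-1/n}\,I_{j+1}^{1/n},
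\]
where $I_{j+1}\ge0$ because $n$ is even. Clearly $\|W\|_{L^\infty}\le p^{-n_j}$. Since $\psi_{j+1}(v_i)\ne0$ for $2\le i\le j$, a change of variables in \eqref{eq:grid} gives $\E W\le2^{n_j}$. Therefore
\[
 |I_j|^{1/n_j}\le2p^{-1/n}\,|I_{j+1}|^{1/n_{j+1}}.
\]
Finally, since $\psi_1(v_i)\ne0$ for all $i$, \eqref{eq:grid} gives $|I_r|^{1/n_r}\le\|g\|_{U^s}$. Combining these bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $r_0:=k2^{k-1}$, let $n\ge r_0/\eps$ be even, and put $s:=nr_0$. For large $N$ we have $\|\nu\|_{U^s}\le2$. The forms in \eqref{eq:cfz-forms} involve different sets of variables, so they are pairwise non-proportional modulo $N$. For any $r\le r_0$ of them, we write
\[
 \prod_{i=1}^r\nu(\psi_i)-1=\sum_{i=1}^r(\nu-1)(\psi_i)\prod_{i'>i}\nu(\psi_{i'}).
\]
By Lemma \ref{lem:holder}, each term on the right has average $O_k(p^{-\eps}\|\nu-1\|_{U^s})=o(1)$.
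\end{proof}

\begin{thebibliography}{99}

\bibitem{BRRS} A. Basu, C. Reiher, V. R\"odl and M. Schacht, \emph{Regularity method for hypergraphs with $4$-cycle-free links}, arXiv:2608.24740.

\bibitem{Beh} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Natl. Acad. Sci. USA 32 (1946), 331--332.

\bibitem{BB} P. Bennett and T. Bohman, \emph{A note on the random greedy independent set algorithm}, Random Structures Algorithms 49 (2016).

\bibitem{BR} B. Bollob\'as and O. Riordan, \emph{Metrics for sparse graphs}, in Surveys in Combinatorics 2009, Cambridge Univ. Press.

\bibitem{Con} D. Conlon, \emph{Combinatorial theorems relative to sparse sets}, arXiv:2608.01525.

\bibitem{CFSZ} D. Conlon, J. Fox, B. Sudakov and Y. Zhao, \emph{The regularity method for graphs with few $4$-cycles}, J. Lond. Math. Soc. 104 (2021), 2376--2401.

\bibitem{CFZ14} D. Conlon, J. Fox and Y. Zhao, \emph{Extremal results in sparse pseudorandom graphs}, Adv. Math. 256 (2014), 206--290.

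\bibitem{CFZ15} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015), 733--762.

\bibitem{CFZnote} D. Conlon, J. Fox and Y. Zhao, \emph{Linear forms from the Gowers uniformity norm}, companion note to \cite{CFZ15}, 2013.

\bibitem{CL} D. Conlon and J. Lee, \emph{Finite reflection groups and graph norms}, Adv. Math. 315 (2017).

\bibitem{EG} J. S. Ellenberg and D. Gijswijt, \emph{On large subsets of $\mathbf{F}_q^n$ with no three-term arithmetic progression}, Ann. of Math. 185 (2017), 339--343.

\bibitem{FHHK} Y. Filmus, H. Hatami, K. Hosseini and E. Kelman, \emph{Sparse graph counting and Kelley--Meka bounds for binary systems}, FOCS 2024.

\bibitem{FP} J. Fox and H. T. Pham, \emph{Popular progression differences in vector spaces}, Int. Math. Res. Not. (2021).

\bibitem{FR} P. Frankl and V. R\"odl, \emph{Extremal problems on set systems}, Random Structures Algorithms 20 (2002), 131--164.

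\bibitem{Gow01} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001), 465--588.

\bibitem{Gow10} W. T. Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. 42 (2010), 573--606.

\bibitem{GT} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008), 481--547.

\bibitem{Hat} H. Hatami, \emph{On generalizations of Gowers norms}, PhD thesis, University of Toronto, 2009.

\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for $3$-progressions}, FOCS 2023.

\bibitem{KRSS} Y. Kohayakawa, V. R\"odl, M. Schacht and J. Skokan, \emph{On the triangle removal lemma for subgraphs of sparse pseudorandom graphs}, in An Irregular Mind, Bolyai Soc. Math. Stud. 21, 2010.

\bibitem{Pas} A. Pascadi, \emph{The sparse regularity method with Schatten norms and entropy}, arXiv preprint, May 2023.

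\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi, \emph{Triple systems with no six points carrying three triangles}, in Combinatorics (Keszthely, 1976), North-Holland, 1978, 939--945.

\bibitem{SSTZ} A. Sah, M. Sawhney, J. Tidor and Y. Zhao, \emph{A counterexample to the Bollob\'as--Riordan conjectures on sparse graph limits}, Combin. Probab. Comput. 30 (2021).

\bibitem{Sz} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. 27 (1975), 199--245.

\end{thebibliography}

\end{document}
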